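\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}

\title[Potential density and moduli of Calabi--Yau threefolds]{Potential density and moduli of Calabi--Yau threefolds of Picard rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

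\begin{document}

\begin{abstract}
We prove that, in a complete $101$-dimensional family of smooth simply connected Calabi--Yau threefolds of Picard rank one,
the members with potentially dense rational points form a dense subset.
Both the density in moduli and the density of rational points hold in the Euclidean topology.
\end{abstract}

\maketitle

\tableofcontents

All varieties below are complex, and number fields are regarded as subfields of $\C$.

\section{Introduction}
\label{section:intro}

Let $X$ be a smooth projective variety defined over a number field.
Rational points on $X$ are \emph{potentially dense} if $X(\Bbbk)$ is Zariski dense in $X$ for some number field $\Bbbk$.
We call $X$ a \emph{Calabi--Yau threefold} if $\dim(X)=3$, $K_X\sim 0$, and $X$ is simply connected.
Among varieties with numerically trivial canonical class, potential density is known for
\begin{itemize}
\item abelian varieties and Enriques surfaces \cite{BT98};
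\item K3 surfaces with an elliptic fibration or with infinite automorphism group \cite{BT00};
\item varieties of lines on many cubic fourfolds \cite{AmerikVoisin};
\item several families of Calabi--Yau threefolds fibred in abelian surfaces or elliptic curves \cite{BHPT,Suzuki}.
\end{itemize}
The last examples answer a question of Tschinkel \cite{Tschinkel}.
They support the following special case of a conjecture of Campana.

\begin{conjecture}[{\cite{Campana}}]
\label{conjecture:Campana}
Rational points are potentially dense on every Calabi--Yau threefold defined over a number field.
\end{conjecture}

The same statement is expected for K3 surfaces, where the main open case is that of Picard rank one (cf. \cite{HassettTschinkel,vanLuijk}).
Nevertheless, it holds on a dense subset of every moduli space of polarized K3 surfaces.
Indeed, the Picard rank jumps in such a family, elliptic K3 surfaces are dense in it, and \cite{BT00} applies to them.

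For Calabi--Yau threefolds, this argument breaks down, because the Picard rank is equal to the second Betti number and cannot jump.
If it is one, then no member of the family has a non-trivial fibration, and every member has a finite group of birational automorphisms.
So, a basic test of Conjecture~\ref{conjecture:Campana} is

\begin{question}
\label{question:moduli}
Is there a moduli space of Calabi--Yau threefolds of Picard rank one
in which the threefolds with potentially dense rational points are dense?
\end{question}

We show that the answer is positive.
Let $V_5$ be the smooth quintic del Pezzo threefold.
Its double covers branched over smooth surfaces in $|-2K_{V_5}|$ are Calabi--Yau threefolds of Picard rank one.
They depend on $101$ moduli, and they form a complete family:
every small deformation of such a threefold is again such a double cover (Lemma~\ref{lemma:complete}).
Our main result is

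\begin{theorem}
\label{theorem:main}
Every non-empty Euclidean open subset of $|-2K_{V_5}|$ contains a smooth surface $Q$ with the following property.
The double cover $X\to V_5$ branched over $Q$ has a model over a number field $\Bbbk$
such that $X(\Bbbk)$ is dense in $X(\C)$ in the Euclidean topology.
\end{theorem}

We do not prove Conjecture~\ref{conjecture:Campana} for all members of this family.
For a general member, we reduce it to the potential density of one explicit elliptic surface (Proposition~\ref{proposition:surface-to-threefold}).
If $V_5$ is replaced by the Mukai--Umemura threefold, this surface becomes rational, and we obtain

\begin{theorem}
\label{theorem:MU}
Let $V_{22}$ be the Mukai--Umemura threefold.
There is a non-empty Zariski open subset of $|-2K_{V_{22}}|$ such that, for every surface $Q$ in it that is defined over $\overline{\Q}$,
the double cover $X\to V_{22}$ branched over $Q$ is a Calabi--Yau threefold of Picard rank one,
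and $X(\Bbbk)$ is dense in $X(\C)$ in the Euclidean topology for some number field $\Bbbk$.
\end{theorem}

This second family is not complete: it has dimension $56$, while $h^{1,2}(X)=65$.

The proofs rely on three known ideas.
First, Calabi--Yau double covers of Fano threefolds are swept out by curves of genus one \cite{LazicPeternell,VoisinLang}.
In Theorem~\ref{theorem:main}, these are the preimages of lines.
They do not form a fibration, since three lines pass through a general point of $V_5$ \cite{FurushimaNakayama}.
Second, rational points can be spread along a family of elliptic curves from a multisection that is ramified in a smooth fibre.
This is the method of Bogomolov and Tschinkel \cite{BT99}, see also \cite{CheltsovTschinkel,HarrisTschinkel}.
Third, we use the arguments of Ciliberto, Harris, Miranda and Green for the density of Noether--Lefschetz loci \cite{CHM}.

The difficulty is to find a multisection with many rational points.
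Our observation is that $V_5$ contains a surface along which one of the three lines is singled out.
The preimage of this surface in $X$ gives a multisection, which is an elliptic surface with $p_g=9$.
Its Picard rank, unlike that of $X$, jumps on a dense subset of the moduli space.

Section~\ref{section:preliminary} collects the facts we need about sections of elliptic schemes and about double covers.
In Section~\ref{section:V5}, we describe the double covers of $V_5$ and the elliptic surfaces attached to them.
Theorems~\ref{theorem:main} and~\ref{theorem:MU} are proved in Sections~\ref{section:proof-main} and~\ref{section:proof-MU}, respectively.

\section{Preliminary results}
\label{section:preliminary}

The results of this section are standard. We include their short proofs.

Let $T$ be a smooth irreducible variety,
let $\cE\to T$ be a smooth projective morphism whose fibres are curves of genus one,
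and let $\sigma_0$ and $\sigma$ be two of its sections.
We take $\sigma_0$ as the origin, so that the sections $m\sigma$ are defined for all $m\in\Z$.

Let $\widetilde{T}$ be the universal cover of $T(\C)$.
The fibre over a point $p\in\widetilde{T}$ is $\C/(\Z+\Z\tau(p))$ for a holomorphic function $\tau$ with $\mathrm{Im}(\tau)>0$,
and $\sigma$ lifts to a holomorphic function $z$ on $\widetilde{T}$. Write
$$
z=\beta_1+\beta_2\tau,
$$
where $\beta_1$ and $\beta_2$ are real-valued real-analytic functions, known as the Betti coordinates of $\sigma$.
We call $\sigma$ \emph{flat} if both of them are constant.

\begin{lemma}
\label{lemma:Kronecker}
If $\sigma$ is not flat, then $\bigcup_{m\in\Z}(m\sigma)(T)$ is dense in $\cE$ in the Euclidean topology.
\end{lemma}

\begin{proof}
Take integers $a$, $b$, $c$ with $(a,b)\ne(0,0)$, and assume that $a\beta_1+b\beta_2=c$ identically. Then
$$
(\beta_1,\beta_2)=(\gamma_1,\gamma_2)+\beta\cdot(b,-a)
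$$
for real constants $\gamma_1$, $\gamma_2$ and a real-valued function $\beta$. The function
$$
\beta=\frac{z-\gamma_1-\gamma_2\tau}{b-a\tau}
$$
is also holomorphic, so it is constant. This is impossible, since $\sigma$ is not flat.

Therefore, each set $\{a\beta_1+b\beta_2=c\}$ is a proper real-analytic subset of $\widetilde{T}$.
By Baire's theorem, the numbers $1$, $\beta_1(p)$, $\beta_2(p)$ are linearly independent over $\Q$ for a dense set of points $p$.
For each such point, the multiples of $\sigma(p)$ are dense in the fibre by Kronecker's theorem.
\end{proof}

\begin{corollary}
\label{corollary:spread}
Suppose that $\cE\to T$, $\sigma_0$ and $\sigma$ are defined over a number field $\Bbbk$, and $\sigma$ is not flat.
If $T(\Bbbk)$ is dense in $T$ in the Zariski or in the Euclidean topology,
then $\cE(\Bbbk)$ is dense in $\cE$ in the same topology.
\end{corollary}

\begin{proof}
Every section $m\sigma$ is defined over $\Bbbk$, so its image lies in the closure of $\cE(\Bbbk)$.
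\end{proof}

We have two ways to check that a section is not flat.

\begin{lemma}
\label{lemma:flat}
Suppose that $\sigma$ is flat.
\begin{enumerate}
\item If $\sigma(p)=\sigma_0(p)$ for some $p\in T$, then $\sigma=\sigma_0$.
\item If $\cE$ is a Zariski open subset of a smooth projective variety with $b_1=0$, then $\sigma$ is torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the constants $\beta_1$ and $\beta_2$ are integers, which gives $\sigma=\sigma_0$.

To prove (2), let $E$ be a fibre.
The value of $\sigma$ in $E=H_1(E,\R)/H_1(E,\Z)$ is fixed by the monodromy.
The fixed points form a closed subgroup of $E$,
whose Lie algebra is the space of monodromy invariants in $H_1(E,\R)\cong H^1(E,\R)$.
By the global invariant cycle theorem \cite[Th\'eor\`eme~4.1.1]{Deligne},
every invariant class is restricted from the given compactification of $\cE$.
So, this Lie algebra is zero, and the subgroup is finite.
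\end{proof}

Finally, we compute the invariants of our threefolds.

\begin{lemma}
\label{lemma:double-cover}
Let $V$ be a smooth Fano threefold with $\mathrm{rk}\,\mathrm{Pic}(V)=1$ and $h^{1,2}(V)=0$,
and let $X\to V$ be the double cover branched over a smooth surface $Q\in|-2K_V|$.
Then $X$ is a Calabi--Yau threefold, $\mathrm{Pic}(X)\cong\Z$, and
$$
h^{1,2}(X)=21+2(-K_V)^3.
$$
\end{lemma}

\begin{proof}
The Hurwitz formula gives $K_X\sim 0$.
The surface $Q$ is an ample divisor in $V$, and it embeds into $X$ as the ramification divisor, which is also ample.
By the Lefschetz theorem, we have $\pi_1(X)\cong\pi_1(Q)\cong\pi_1(V)=1$, and the restriction $H^2(X,\Q)\to H^2(Q,\Q)$ is injective.
The covering involution fixes $Q$ pointwise, so it acts trivially on $H^2(X,\Q)$.
Hence $b_2(X)=b_2(V)=1$, and $\mathrm{Pic}(X)\cong\Z$.

For the topological Euler characteristics, we have $\chi(V)=4$ and
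$$
\chi(Q)=2c_1(V)\cdot\big(c_2(V)+2c_1(V)^2\big)=48+4(-K_V)^3.
$$
The last assertion now follows from $2-2h^{1,2}(X)=\chi(X)=2\chi(V)-\chi(Q)$.
\end{proof}

\section{Double covers of the quintic del Pezzo threefold}
\label{section:V5}

Let $M_d$ be the space of forms of degree $d$ in two variables $u$ and $v$.
Following Mukai and Umemura \cite{MukaiUmemura},
we realize $V=V_5$ as the closure in $\bP(M_6)=\bP^6$ of the $\mathrm{PGL}_2$-orbit of the form
$$
uv(u^4-v^4).
$$
Then $V$ is defined over $\Q$. Let $H$ be its hyperplane section.
Recall from \cite{MukaiUmemura,KPS} that $V$ is smooth, and
$$
\mathrm{Pic}(V)=\Z H,\qquad -K_V\sim 2H,\qquad H^3=5,\qquad h^{1,2}(V)=0,\qquad \mathrm{Aut}(V)\cong\mathrm{PGL}_2.
$$

Set $A=H^0(V,\cO_V(4H))$. The Riemann--Roch formula gives $\dim(A)=105$.
We view the elements of $A$ as functions of degree $4$ on the affine cone over $V$.
For a non-zero $q\in A$, we let $Q_q\subset V$ be its zero divisor,
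and we let $\pi\colon X_q\to V$ be the double cover given by
$$
w^2=q.
$$
If $Q_q$ is smooth, then $X_q$ is a Calabi--Yau threefold of Picard rank one with $h^{1,2}(X_q)=101$ by Lemma~\ref{lemma:double-cover}.

\begin{lemma}
\label{lemma:complete}
Suppose that $Q_q$ is smooth.
Then the classifying map from a small neighbourhood of $q$ in $A$ to the Kuranishi space of $X_q$ is open.
\end{lemma}

\begin{proof}
We have $H^0(X_q,\pi^*H)=H^0(V,H)\oplus H^0(V,-H)=H^0(V,H)$, so $\pi$ is given by $|\pi^*H|$.
An isomorphism between two of our double covers preserves the class $\pi^*H$, since it is the only ample class of degree $10$.
Hence it descends to an automorphism of $V$ that matches the branch surfaces.
It follows that the fibres of the classifying map have dimension at most
$$
1+\dim\mathrm{Aut}(V)=4=105-101.
$$
The Kuranishi space is an analytic germ in $H^1(X_q,T_{X_q})\cong\C^{101}$,
and a holomorphic map from an open subset of $\C^{105}$ to $\C^{101}$ whose fibres have dimension at most $4$ is open.
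\end{proof}

Thus, Theorem~\ref{theorem:main} does answer Question~\ref{question:moduli}.

Now we construct curves and surfaces in $X_q$.
Let $x$ and $y$ be non-proportional forms in $M_1$.
If $ab\ne 0$, then the sextic $xy(ax^4+by^4)$ lies in the open orbit in $V$, and every point of this orbit can be written in this way.
Therefore, the lines
$$
L_{x,y}=\big\{[ax^5y+bxy^5]\ \big|\ (a:b)\in\bP^1\big\}
$$
are contained in $V$, and their union is dense in $V$.

Set $P=\bP(M_1)\times\bP(M_1)$, and define $\nu\colon P\to V$ by
$$
\nu\big([x],[y]\big)=[x^5y].
$$
The morphism $\nu$ is injective.
It is an immersion away from the diagonal,
since there the differential of the map $(x,y)\mapsto x^5y$ has the three-dimensional image $x^4yM_1+x^5M_1=x^4M_2$.
Note that the point $[x^5y]$ lies on $L_{x,y}$ and determines this line.

Let $S_q=P\times_V X_q$. This is the double cover of $P$ given by
$$
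w^2=q(x^5y).
$$
Let $B_q\subset P$ be the zero scheme of the form $q(x^5y)$, which has bidegree $(20,4)$,
and let $f\colon S_q\to\bP^1$ be the projection to the coordinate $[x]$.
We denote by $\cU$ the set of all $q\in A$ that satisfy the following four conditions:
\begin{itemize}
\item[(i)] $Q_q$ is a smooth surface;
\item[(ii)] $B_q$ is a smooth curve;
\item[(iii)] for every $x\ne 0$, the binary quartic $y\mapsto q(x^5y)$ is not a square (in particular, it is not zero);
\item[(iv)] there is a point $([x],[y])\in B_q$ with $[x]\ne[y]$ such that $L_{x,y}\cap Q_q$ consists of exactly four points.
\end{itemize}
Each of these conditions is Zariski open on the set of $q$ with $B_q\ne P$.
This is clear for (i) and (ii). For (iii), it holds because squares form a closed cone and $\bP(M_1)$ is proper.
For (iv), it holds because the curves $B_q$ form a flat family, and flat morphisms are open.
So, the set $\cU$ is Zariski open. We will see in Lemma~\ref{lemma:example} that it is not empty.

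\begin{proposition}
\label{proposition:surface-to-threefold}
Suppose that $q$ is defined over a number field $\Bbbk$ and satisfies $\mathrm{(i)}$, $\mathrm{(ii)}$, $\mathrm{(iv)}$.
If $S_q(\Bbbk)$ is dense in $S_q$ in the Zariski or in the Euclidean topology,
then $X_q(\Bbbk)$ is dense in $X_q$ in the same topology.
\end{proposition}

\begin{proof}
By (ii), the surface $S_q$ is smooth and irreducible.
Let $T\subset S_q$ be the open set of points $p$ lying over pairs $([x],[y])$ such that $[x]\ne[y]$ and $|L_{x,y}\cap Q_q|=4$.
Write $L_p=L_{x,y}$, and set
$$
\cE=\big\{(p,z)\in T\times X_q\ \big|\ \pi(z)\in L_p\big\}.
$$
Then $\cE$ is a double cover of a $\bP^1$-bundle over $T$, branched at four distinct points in every fibre.
So, $\cE\to T$ is a smooth projective family of curves of genus one.

Let $\widetilde{\nu}\colon S_q\to X_q$ be the projection, and let $\iota$ be the covering involution of $X_q$.
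Since $\pi(\widetilde{\nu}(p))\in L_p$, we have two sections
$$
\sigma(p)=\big(p,\widetilde{\nu}(p)\big),\qquad \sigma_0(p)=\big(p,\iota(\widetilde{\nu}(p))\big),
$$
both defined over $\Bbbk$.
They agree precisely at the points of $T$ that lie over $B_q$.
These points form a proper subset of $T$, which is non-empty by (iv).
Hence $\sigma$ is not flat by Lemma~\ref{lemma:flat}(1), and $\cE(\Bbbk)$ is dense in $\cE$ by Corollary~\ref{corollary:spread}.
It remains to note that the projection $\cE\to X_q$ is dominant, because the lines $L_p$ sweep out a dense subset of $V$.
\end{proof}

Next, we study the surface $S=S_q$ for $q\in\cU$.
Let $F$ be a fibre of $f$, and let $G$ be a fibre of the projection to the coordinate $[y]$. Then $F\cdot G=2$.
The general fibre of $f$ has genus one, and all fibres of $f$ are irreducible and reduced by (iii).
The double cover formulas give
$$
K_S\sim 8F,\qquad p_g(S)=9,\qquad h^1(S,\cO_S)=h^1(P,\cO_P)+h^1\big(P,\cO_P(-10,-2)\big)=0.
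$$
In particular, every section $\Sigma$ of $f$ satisfies $\Sigma^2=-10$ by adjunction.

\begin{lemma}
\label{lemma:odd}
Let $q\in\cU$, and let $D$ be a divisor on $S_q$. If $D\cdot F$ is odd, then $f$ has a section.
If $D\cdot F=1$ and $D^2=-10$, then $D$ is linearly equivalent to a section.
\end{lemma}

\begin{proof}
For the first assertion, we may add a multiple of $G$ to $D$ and assume that $D\cdot F=1$.
By the Riemann--Roch theorem, the restriction of $D$ to the generic fibre of $f$ is linearly equivalent to a rational point.
The closure of this point is a section $\Sigma$.
Since all fibres of $f$ are irreducible and reduced, we get $D\sim\Sigma+mF$ for some $m\in\Z$.
Then $D^2=-10+2m$, which gives the second assertion.
\end{proof}

\begin{proposition}
\label{proposition:section}
Suppose that $q\in\cU$ is defined over a number field $\Bbbk$, and $f$ has a section defined over $\Bbbk$.
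Then $X_q(\Bbbk)$ is Zariski dense in $X_q$.
If $\sqrt{-1}\in\Bbbk$, then it is also dense in the Euclidean topology.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the section, and let $\Sigma_0$ be its image under the covering involution of $S_q\to P$.
The curve $B_q$ is smooth and ample, hence irreducible, and it has degree $4$ over the base of $f$.
So, $\Sigma$ is not contained in the ramification curve, and $\Sigma\ne\Sigma_0$.

Let $T\subset\bP^1$ be the open set over which $f$ is smooth, and take $\Sigma_0$ as the origin of $f^{-1}(T)\to T$.
If $\Sigma$ were torsion, then a non-zero multiple of $\Sigma-\Sigma_0$ would be linearly equivalent to a multiple of $F$.
This is impossible, since
$$
(\Sigma-\Sigma_0)^2=-20-2\,\Sigma\cdot\Sigma_0<0.
$$
As $b_1(S_q)=0$, Lemma~\ref{lemma:flat}(2) shows that $\Sigma$ is not flat.

The set $T(\Bbbk)$ is Zariski dense in $T$, and it is dense in the Euclidean topology if $\sqrt{-1}\in\Bbbk$.
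By Corollary~\ref{corollary:spread}, the same is true for $S_q(\Bbbk)$ in $S_q$.
Now apply Proposition~\ref{proposition:surface-to-threefold}.
\end{proof}

We conclude this section by constructing elements of $\cU$ for which $f$ has a section.
Fix a form $s$ of degree $10$ on $M_1$ with rational coefficients and simple zeros such that $s(v)\ne 0$. Set
$$
A_s=\big\{q\in A\ \big|\ q(x^5v)=s(x)^2\ \text{for all}\ x\in M_1\big\}.
$$
For $q\in A_s$, the equations $y=v$ and $w=s(x)$ define a section of $f$.

\begin{lemma}
\label{lemma:example}
One has $A_s\cap\cU\ne\varnothing$.
\end{lemma}

\begin{proof}
Let $C\subset V$ be the curve formed by the points $[x^5v]$.
It is a rational normal quintic in the hyperplane $\Pi\subset\bP^6$ of sextics divisible by $v$.
So, it is projectively normal, and it is a scheme-theoretic intersection of quadrics in $\bP^6$.
In particular, $A_s$ is a non-empty affine space, parallel to the subspace $A_0\subset A$ of sections vanishing on $C$.
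Moreover, $B_q\ne P$ for all $q\in A_s$.
Since the conditions (i)--(iv) are open, it is enough to satisfy each of them separately.

We start with (i) and (ii).
The base locus of the linear system spanned by $A_s$ consists of the ten points $[x_i^5v]$, where $[x_1],\ldots,[x_{10}]$ are the zeros of $s$.
Their preimages in $P$ are the points $p_i=([x_i],[v])$.
By Bertini's theorem, for a general $q\in A_s$, the surface $Q_q$ and the curve $B_q$ are smooth away from these points.
Since $[x_i]\ne[v]$, the morphism $\nu$ is an immersion at $p_i$, so the image of its differential is not contained in the tangent line of $C$.
Hence the pull-back to $P$ of some element of $A_0$ has non-zero differential at $p_i$.
Therefore, the pull-back of a general $q\in A_s$ has non-zero differential at every $p_i$.
Then $B_q$ is smooth at $p_i$, and $Q_q$ is smooth at $\nu(p_i)$.

To check (iii), fix $x\ne 0$, and let $\ell_x\subset V$ be the line formed by the points $[x^5y]$.
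Restriction to $\ell_x$ is an affine map from $A_s$ to the four-dimensional affine space $R_x$ of quartics in $y$ whose value at $v$ is $s(x)^2$.
The squares in $R_x$ form a subset of dimension $2$.

If $[x]\ne[v]$, then $\ell_x\not\subset\Pi$.
Multiplying the equation of $\Pi$ by cubic forms, we see that $A_s\to R_x$ is surjective.
So, the elements of $A_s$ that restrict to a square on $\ell_x$ have codimension $2$.
If $[x]=[v]$, we choose a quadric that contains $C$ and does not contain $\ell_x$.
Multiplying its equation by quadratic forms, we see that the image of $A_s\to R_x$ has dimension at least $3$,
so the corresponding subset of $A_s$ has positive codimension.
Since $[x]$ varies in a curve, a general $q\in A_s$ satisfies (iii).

Finally, choose $x$ and $y$ such that $x$, $y$, $v$ are pairwise non-proportional.
Apart from $[x^5y]$ and $[xy^5]$, the line $L_{x,y}$ consists of sextics without multiple roots, so it is disjoint from $C$.
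Hence two general quadrics containing $C$ restrict to coprime quadratic forms on $L_{x,y}$.
The ideal generated by two coprime binary quadratic forms contains all quartics.
Thus, every quartic on $L_{x,y}$ is the restriction of some $q\in A_s$.
Taking a quartic with four simple zeros, one of which is $[x^5y]$, we get (iv).
\end{proof}

\begin{remark}
\label{remark:Q}
The affine space $A_s$ is defined over $\Q$, so its open subset $A_s\cap\cU$ has rational points.
For each such point $q$, the set $X_q(\Q)$ is Zariski dense in $X_q$ by Proposition~\ref{proposition:section}.
\end{remark}

\section{The proof of Theorem~\ref{theorem:main}}
\label{section:proof-main}

We keep the notation of Section~\ref{section:V5}.
In view of Proposition~\ref{proposition:section}, the main step is the following result.

\begin{theorem}
\label{theorem:sections-dense}
The set of all $q\in\cU$ such that $f\colon S_q\to\bP^1$ has a section is dense in $\cU$ in the Euclidean topology.
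\end{theorem}

We prove it by the method of \cite{CHM}, see also \cite[\S~5.3]{VoisinBook}.
The surfaces $S_q$ form a smooth projective family over the connected manifold $\cU$.
Let $\cF\to\cU$ be the holomorphic vector bundle with fibres
$$
\cF_q=H^{2,0}(S_q)\oplus H^{1,1}(S_q).
$$
Each $\cF_q$ has codimension $p_g(S_q)=9$ in $H^2(S_q,\C)$.
Over an open ball $\Delta\subset\cU$, parallel transport identifies the lattices $H^2(S_q,\Z)/\mathrm{torsion}$ with one lattice $\Lambda$.
This gives a holomorphic map
$$
\phi_\Delta\colon\cF\vert_\Delta\to\Lambda\otimes\C,\qquad (q,\mu)\mapsto\mu.
$$
Parallel transport preserves the intersection form and the classes of $F$ and $G$. Note also that
\begin{equation}
\label{equation:96}
\dim\big(\cF\vert_\Delta\big)-\dim\big(\Lambda\otimes\C\big)=105-9=96.
\end{equation}

Let $\cF^\circ\subset\cF$ be the set of points at which the maps $\phi_\Delta$ are submersions.
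This condition does not depend on the choice of $\Delta$, and $\cF\setminus\cF^\circ$ is a closed analytic subset.

\begin{lemma}
\label{lemma:submersion}
The set $\cF^\circ$ is dense in $\cF$.
\end{lemma}

\begin{proof}
Since $\cF$ is connected, it suffices to show that $\cF^\circ\ne\varnothing$.
Using Lemma~\ref{lemma:example}, choose a point in $A_s\cap\cU$ and a ball $\Delta\subset\cU$ around it.
Let $\lambda\in\Lambda$ be the class of the section $\{y=v,\ w=s(x)\}$. Then
$$
\lambda\cdot F=1,\qquad \lambda\cdot G=0,\qquad \lambda^2=-10.
$$
The fibre $\phi_\Delta^{-1}(\lambda)$ is isomorphic to the non-empty analytic set
$$
Z=\big\{q\in\Delta\ \big|\ \lambda\in\cF_q\big\}.
$$

We claim that $\dim(Z)\leqslant 96$. Take $q\in Z$.
The class $\lambda$ is real, so it has type $(1,1)$ on $S_q$, and it is the class of a divisor by the Lefschetz theorem on $(1,1)$-classes.
By Lemma~\ref{lemma:odd}, it is the class of a section $\Sigma$ of $f$.
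Since $\Sigma\cdot G=0$, the coordinate $[y]$ takes a constant value $[y_0]$ on $\Sigma$.
Hence the form
$$
x\mapsto q(x^5y_0)
$$
of degree $20$ is a square.
For a fixed $y_0$, the points $[x^5y_0]$ form a rational normal quintic,
so $A$ surjects onto the $21$-dimensional space of forms of degree $20$ in $x$.
The squares form a subset of dimension $11$ in this space.
Letting $[y_0]$ vary, we obtain
$$
\dim(Z)\leqslant 105-10+1=96,
$$
as claimed.

Assume that $\phi_\Delta$ is nowhere a submersion.
By \eqref{equation:96} and the rank theorem,
its fibres have local dimension at least $97$ at every point of the dense open set where its differential has the largest rank.
The local dimension of fibres is upper semicontinuous, so the same bound holds at every point of $\cF\vert_\Delta$.
This contradicts the claim.
\end{proof}

\begin{lemma}
\label{lemma:real}
Suppose that $\cF^\circ\cap\cF_q\ne\varnothing$. Then $\cF^\circ\cap\cF_q$ contains a real class.
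\end{lemma}

\begin{proof}
Let $\nabla$ be the Gauss--Manin connection.
For $\mu\in\cF_q$, choose a local holomorphic section $\widetilde{\mu}$ of $\cF$ through $\mu$, and consider the linear map
$$
\theta_\mu\colon T_q\,\cU\to H^2(S_q,\C)/\cF_q,\qquad \xi\mapsto\nabla_\xi\widetilde{\mu}.
$$
It does not depend on the choice of $\widetilde{\mu}$, and it depends linearly on $\mu$.
Moreover, $\mu\in\cF^\circ$ if and only if $\theta_\mu$ is surjective.
By Griffiths transversality, $\theta_\mu=0$ for $\mu\in H^{2,0}(S_q)$.
Therefore, $\cF^\circ$ meets $H^{1,1}(S_q)$ in a non-empty Zariski open subset.
Real classes are Zariski dense in $H^{1,1}(S_q)$, so this subset contains one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:sections-dense}]
Let $\Delta\subset\cU$ be any open ball.
By Lemmas~\ref{lemma:submersion} and~\ref{lemma:real},
the map $\phi_\Delta$ is a submersion at some point whose image $\mu$ lies in $\Lambda\otimes\R$.
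So, the image of $\phi_\Delta$ contains a neighbourhood of $\mu$.
This image is invariant under scaling.
Hence it contains a non-empty open cone in $\Lambda\otimes\R$.
Such a cone contains balls of arbitrarily large radius, so it meets every coset of $2\Lambda$ in $\Lambda$.

On the other hand, $\Lambda$ contains a class whose intersection with $F$ is $1$.
Indeed, since $\cU$ is connected, we can transport the class of a section from a point of $A_s\cap\cU$.
It follows that there are $q\in\Delta$ and $\lambda\in\Lambda\cap\cF_q$ such that $\lambda\cdot F$ is odd.
Then $\lambda$ is the class of a divisor on $S_q$, and $f$ has a section by Lemma~\ref{lemma:odd}.
\end{proof}

It remains to pass from $\C$ to number fields.

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Let $\Omega\subset A\setminus\{0\}$ be the preimage of the given open subset of $|-2K_V|=\bP(A)$.
For an integer $e\geqslant 0$, let $N_e$ be the set of triples $(q,\eta,r)$,
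where $q\in A$, the map $\eta\colon M_1\to M_1$ is a non-zero homogeneous polynomial map of degree $e$,
and $r$ is a form of degree $10+2e$ on $M_1$ such that
$$
q\big(x^5\eta(x)\big)=r(x)^2
$$
for all $x\in M_1$.
If $q\in\cU$, such a triple gives the section of $f$ defined generically by $y=\eta(x)$ and $w=r(x)$,
and every section arises in this way for some $e$.

By Theorem~\ref{theorem:sections-dense}, the preimage of $\Omega\cap\cU$ in $N_e$ is non-empty for some $e$.
This preimage is open in the Euclidean topology.
Since $N_e$ is a locally closed algebraic set defined over $\Q$, its $\overline{\Q}$-points are dense in it in this topology.
Thus, we can find $q\in\Omega\cap\cU$ and a section of $f\colon S_q\to\bP^1$ that are both defined over a number field $\Bbbk$.
Enlarging $\Bbbk$, we may assume that $\sqrt{-1}\in\Bbbk$.
Then $Q_q$ is smooth, and $X_q(\Bbbk)$ is dense in $X_q(\C)$ by Proposition~\ref{proposition:section}.
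\end{proof}

\section{The proof of Theorem~\ref{theorem:MU}}
\label{section:proof-MU}

Now we let $V=V_{22}$ be the closure in $\bP(M_{12})$ of the $\mathrm{PGL}_2$-orbit of the icosahedral form
$$
uv\big(u^{10}+11u^5v^5-v^{10}\big).
$$
By \cite{MukaiUmemura}, it is a smooth Fano threefold of Picard rank one with $(-K_V)^3=22$ and $h^{1,2}(V)=0$,
and $-K_V$ is the class of a hyperplane section.
For a non-zero $q\in H^0(V,-2K_V)$, define $Q_q$ and $\pi\colon X_q\to V$ as before.
If $Q_q$ is smooth, then $X_q$ is a Calabi--Yau threefold of Picard rank one with $h^{1,2}(X_q)=65$ by Lemma~\ref{lemma:double-cover}.

For non-proportional $x,y\in M_1$, the role of the line $L_{x,y}$ is played by the smooth conic
$$
C_{x,y}=\Big\{\big[xy\big(a^2x^{10}+11ab\,x^5y^5-b^2y^{10}\big)\big]\ \Big|\ (a:b)\in\bP^1\Big\}.
$$
Rescaling $x$ and $y$, we see that its points with $ab\ne 0$ lie in the open orbit.
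So, these conics are contained in $V$, and they cover the open orbit.
The conic $C_{x,y}$ passes through $[x^{11}y]$.
We define $\nu\colon P\to V$ by $\nu([x],[y])=[x^{11}y]$, and we set $S_q=P\times_V X_q$.
This is the double cover of $P$ given by
$$
w^2=q(x^{11}y),
$$
and its branch locus $B_q$ now has bidegree $(22,2)$.

A general $q$ satisfies the conditions (i), (ii), (iv) of Section~\ref{section:V5}, with $C_{x,y}$ in place of $L_{x,y}$.
For (i) and (ii), this follows from Bertini's theorem.
Condition (iv) is again open on the set of $q$ with $B_q\ne P$.
To see that it can be satisfied there, note that quadrics cut out the complete linear system of degree $4$ on a fixed conic $C_{x,y}$.
So, some $q$ has four simple zeros on this conic, vanishes at $[x^{11}y]$, and does not vanish at $[xy^{11}]$.

Suppose that $q$ satisfies these three conditions and is defined over $\overline{\Q}$.
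The general fibre of the projection of $S_q$ to the coordinate $[x]$ is a double cover of $\bP^1$ branched at two points.
By Tsen's theorem, $S_q$ is rational over $\overline{\Q}$, hence over some number field $\Bbbk$ containing $\sqrt{-1}$.
Then $S_q(\Bbbk)$ is dense in $S_q(\C)$ in the Euclidean topology.

The proof of Proposition~\ref{proposition:surface-to-threefold} uses only that the lines $L_{x,y}$ form a family of smooth rational curves defined over $\Q$,
pass through the points $\nu([x],[y])$, sweep out a dense subset of $V$, and have intersection number $4$ with $Q_q$.
The conics $C_{x,y}$ have all these properties.
Therefore, $X_q(\Bbbk)$ is dense in $X_q(\C)$ in the Euclidean topology, and Theorem~\ref{theorem:MU} is proved.

\end{document}
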